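# Smooth blow-up with prescribed rates for the mass-critical vector Schrödinger equation on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing quintic Schrödinger equation for $\mathbb C^N$-valued functions on the line. It is mass-critical and pseudoconformally invariant, and it has the same ground state as the scalar equation. For $N\ge2$, we prove that every smooth function $\lambda(t)\sim t^k$, $k\ge2$, is the concentration scale of a one-bubble blow-up solution that is Schwartz for $t>0$ and has mass arbitrarily close to that of the ground state. For $N\ge3$, such solutions can blow up faster than any given function. We also obtain global Schwartz solutions with corresponding growth in infinite time. The solutions lie exactly at the global existence threshold given by the sharp Lieb–Thirring inequality, so Merle's classification of threshold blow-up does not extend to orthonormal systems.

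The collapse is steered by a radiation that stays smooth on each side of the singular point up to the blow-up time. The force that it exerts on the scale is indefinite, because the even and odd scattering lengths of the soliton potential have opposite signs.

## 1. Introduction

### 1.1. The vector quintic Schrödinger equation

We consider
$$
i\partial_tU+\partial_x^2U+|U|^4U=0,\qquad U=(u_1,\dots,u_N):I\times\mathbb R\to\mathbb C^N. \tag{NLS}
$$
When the $u_j$ are orthogonal, this is the mass-critical Schrödinger equation for the density matrix $\sum_j|u_j\rangle\langle u_j|$; see [5, 6] for equations of this type. The flow conserves the energy, the Gram matrix, and hence the mass:
$$
E[U]=\int\tfrac12|U_x|^2-\tfrac16|U|^6,\qquad G[U]=\Big(\int\bar u_ju_l\Big)_{j,l},\qquad M[U]=\operatorname{tr}G[U].
$$
It commutes with the unitary group of $\mathbb C^N$, the $L^2$ scaling, and the pseudoconformal transform
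$$
U\mapsto t^{-1/2}e^{ix^2/(4t)}\,\overline U(1/t,x/t). \tag{1.1}
$$
The ground state is
$$
Q(y)=3^{1/4}\operatorname{sech}^{1/2}(2y),\qquad -Q''+Q=Q^5,\qquad M_Q:=\int Q^2=\tfrac{\sqrt3}{2}\pi .
$$

Read and Schulz [26] recently proved the sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues. In dual form it reads
$$
E[U]\ge\tfrac12\big(1-\|G[U]\|_{\rm op}^2/M_Q^2\big)\|U_x\|_{L^2}^2 .
$$
Solutions with $\|G[U]\|_{\rm op}<M_Q$ are therefore global, whatever their total mass. Applying (1.1) to $(e^{it}Q,0,\dots,0)$ shows that this threshold is sharp.

### 1.2. Blow-up dynamics near the ground state

We place the blow-up time at $t=0$ and approach it from the right.

Consider first the scalar mass-critical equation. Merle [19] proved that finite-time $H^1$ blow-up at the threshold is given, up to symmetries, by the pseudoconformal image of the ground state. Its rate is $\|\nabla u(t)\|_{L^2}\sim t^{-1}$. Slightly above the threshold, Bourgain and Wang [1] constructed further solutions with this rate, and the log-log regime was established by Perelman [22] and Merle–Raphaël [20, 21]. Raphaël [24] showed that every other blow-up solution in this mass range satisfies $\|\nabla u(t)\|_{L^2}\gtrsim t^{-1}$.

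Whether strictly faster blow-up occurs in this range is a long-standing question; see [17, Section 1.2]. Martel and Raphaël [17] obtained the rate $t^{-1}|\log t|$ by colliding several bubbles, which takes at least twice the ground state mass. They also point out that no upper bound on the rate is known. The recent universal estimates of Kwak and Kwon [15] bound the rate from below.

For systems, Cheng, Ma and Zheng [4] classified the solutions of minimal total mass of a cubic system in the plane. Hong, Kwon and Yoon [6] treated the dichotomy below the Lieb–Thirring threshold for a mass-supercritical model.

For (NLS), this leaves two questions.

**Q1.** Can a smooth, localized solution with mass close to $M_Q$ blow up faster than $t^{-1}$? Is there any upper bound on its rate?

**Q2.** Does blow-up at the threshold $\|G[U]\|_{\rm op}=M_Q$ always occur at the rate $t^{-1}$?

We answer Q2 and the first part of Q1 for all $N\ge2$, and the second part of Q1 for all $N\ge3$. Our method does not apply to $N=1$.

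### 1.3. Main results

A *Schwartz solution* on an interval $I$ is a solution in $C^\infty(I;\mathcal S(\mathbb R))$. We say that a solution on $(0,t_0]$ *concentrates one bubble at scale* $\lambda(t)$ if, for some real $\gamma(t)$ and some $z^*\in H^1(\mathbb R;\mathbb C^{N-1})$,
$$
U(t)-\Big(\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}Q\Big(\frac{\cdot}{\lambda(t)}\Big),\ z^*\Big)\to0\quad\text{in }H^1\text{ as }t\to0. \tag{1.2}
$$
In that case $\lambda(t)\|U_x(t)\|_{L^2}\to\|Q'\|_{L^2}$.

**Theorem 1.1** (Prescribed scale). *Let $N\ge2$, let $k\ge2$ be an integer, and let $\lambda$ be a real function, smooth near $0$, with $\lambda(t)=ct^k+O(t^{k+1})$ and $c>0$. Let $m_2,\dots,m_N>0$. Then there is a Schwartz solution $U$ of (NLS) on some interval $(0,t_0]$ that concentrates one bubble at scale $\lambda(t)$ and satisfies*
$$
G[U]=\operatorname{diag}(M_Q,m_2,\dots,m_N).
$$

The second result concerns scales $\lambda_0\in C^\infty((0,1])$ such that $\lambda_0>0$, $\dot\lambda_0>0$, $\lambda_0(0+)=0$, and
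$$
\lambda_0^{(j)}=(1+o(1))\,(\dot\lambda_0/\lambda_0)^j\lambda_0\quad\text{as }t\to0,\ \text{for every }j\ge2. \tag{1.3}
$$
Examples are $e^{-1/t}$ and $\exp(-e^{1/t})$.

**Theorem 1.2** (Arbitrarily fast blow-up). *Let $N\ge3$ and $\delta>0$, and let $\lambda_0$ be as above. Then there is a Schwartz solution $U$ on some interval $(0,t_0]$ with*
$$
\|G[U]\|_{\rm op}=M_Q,\qquad M[U]<M_Q+\delta, \tag{1.4}
$$
*that concentrates one bubble at a scale $\lambda=(1+o(1))\lambda_0$. Given any continuous $\omega:(0,1]\to(0,\infty)$, one can choose $\lambda_0$ so that $\|U_x(t)\|_{L^2}/\omega(t)\to\infty$ as $t\to0$.*

**Corollary 1.3** (Infinite-time blow-up). *Let $\delta>0$. If $N\ge2$, then for every integer $n\ge1$ there is a forward global Schwartz solution satisfying (1.4) and $t^{-n}\|U_x(t)\|_{L^2}\to\|Q'\|_{L^2}$ as $t\to\infty$. If $N\ge3$, there are forward global Schwartz solutions satisfying (1.4) whose gradient norm grows faster than any given continuous function.*

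*Remark 1.4 (Orthonormal systems).* For small $m_j$, Theorem 1.1 gives solutions satisfying (1.4). For $m_j=M_Q$, the components of $M_Q^{-1/2}U(t)$ are orthonormal. Every rate $t^{-k}$, $k\ge2$, therefore occurs for orthonormal families at the Lieb–Thirring threshold.

*Remark 1.5 (The asymptotic profile).* The function $z^*$ vanishes at the origin and is smooth on each closed half-line, with nonzero one-sided slopes. In [1], the profile vanishes to high order, so that it hardly interacts with the bubble. Here the interaction determines the rate.

*Remark 1.6 (Other equations).* Continua of rates are known for wave maps [14], Schrödinger maps [23], the critical gKdV equation [16], and the radial Chern–Simons–Schrödinger equation [12]. Those constructions involve limited regularity or slow decay. The selection of the rate by the radiation is the theme of [7, 12]. Discrete families of rates for smooth solutions of Schrödinger-type equations were constructed in [8, 9, 13]. In these three works the soliton is static and has an algebraic tail, whereas $e^{it}Q$ oscillates and decays exponentially.

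*Remark 1.7 (Limitations).* The components of (NLS) interact only through their moduli, so the fast phase $\gamma$ does not enter our profile equations. This fails for $N=1$, where the bubble and the radiation interfere. We also do not claim that the scales above are the only ones possible for Schwartz solutions.

### 1.4. Strategy of the proof

Write $U=(u,v)$, where $u$ is scalar and carries the bubble.

*1. The force on the scale.* At distance $O(\lambda)$ from the origin, $v\approx\lambda\phi(x/\lambda)$ with $\phi''+Q^4\phi=0$. Hence $\phi=h_eA_e+h_oA_o$, where $A_e$ is even, $A_o$ is odd, and they behave like $y-a_e$ and $y-a_o$ as $y\to+\infty$. The equation for $u$ is solvable at the next order only if
$$
\ddot\lambda\approx q(h_e,h_o):=-\frac{4}{\|yQ\|_{L^2}^2}\big(a_e|h_e|^2+a_o|h_o|^2\big). \tag{1.5}
$$
We prove $a_e>0>a_o$, so $q$ takes every real value. The sign of $a_e$ comes from conjugation to a repulsive potential, using the classical Darboux factorization (see [3]).

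*2. Modified profiles.* We match inner and outer expansions to all orders, in the spirit of [14, 23]. The singular part is Schwartz in $x/\lambda$. The regular part consists of two Schwartz functions of $x$, one for each half-line. Both parts are smooth in $t$ up to $t=0$. Formal power series suffice for Theorem 1.1. For Theorem 1.2, we first solve an exact control problem for the force (1.5), and then expand in powers of $\lambda_0$.

*3. Modulation analysis.* We show that the linearized flow around the profile grows at most like a power of $1/\lambda$. The mass of $u$ and the orthogonality of $u$ and $v$ remove the negative directions of the energy. The main difficulty is that the radiation can be much stronger than the net force $\ddot\lambda$. We handle this by adding to each null direction of the bubble the response of the radiation. The resulting tail is truncated at $|x|\sim1$, as is done for the profiles in [11].

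*4. Exact solutions.* The error of the profile is smaller than every power of $\lambda$. We remove it by solving from the singular time, following the general scheme of [1, 18, 25].

**Organization of the paper.** Section 2 contains the linear theory, Section 3 the profiles, and Section 4 the bound on the linearized flow. The main results are proved in Section 5. The appendices are needed only for Theorem 1.2.

## 2. Preliminaries

### 2.1. Notation

We write $\|\cdot\|$ for the $L^2$ norm, $\langle g_1,g_2\rangle=\operatorname{Re}\int\bar g_1\cdot g_2$, $\langle y\rangle=(1+y^2)^{1/2}$, and $\Lambda=\frac12+y\partial_y$. Let $f(U)=|U|^4U$, with real derivative
$$
f'(U)X=|U|^4X+4|U|^2\operatorname{Re}(\bar U\cdot X)U .
$$
Fix an even cutoff $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $\chi_\pm=\mathbf 1_{\pm y>0}(1-\chi)$. For $m\ge1$, let $\Sigma^m$ be the algebra with norm $\sum_{a+b\le m}\|x^a\partial_x^bg\|$.

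We use the standard local theory [2]. In particular, a solution with Schwartz data remains Schwartz throughout its $H^1$ lifespan.

### 2.2. Linearization

Let
$$
L_+=-\partial_y^2+1-5Q^4,\qquad L_-=-\partial_y^2+1-Q^4,\qquad Lp=L_+\operatorname{Re}p+iL_-\operatorname{Im}p .
$$
We recall from [27] that
$$
\ker L_+=\mathbb RQ',\qquad \ker L_-=\mathbb RQ,\qquad L_+\Lambda Q=-2Q,
$$
that $L_-\ge0$, and that $L_+\ge0$ on $Q^\perp$.

**Lemma 2.1** (Solvability and coercivity).

*(i) Let $F\in\mathcal S$ and $c\in\mathbb R$. The system $Lp+i\sigma Q=F$, $\langle p,Q\rangle=c$ has a solution $(p,\sigma)\in\mathcal S\times\mathbb R$ if and only if*
$$
\langle F,Q'\rangle=0,\qquad\langle F,\Lambda Q\rangle=-2c. \tag{2.1}
$$
*The solution can be chosen linear and continuous in $(F,c)$, with $p$ even if $F$ is even.*

*(ii) There are $c_*,C>0$ such that, for $p\in H^1$ orthogonal to $iQ$, $\Lambda Q$ and $Q'$,*
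$$
\langle Lp,p\rangle\ge c_*\|p\|_{H^1}^2-C\langle p,Q\rangle^2 .
$$

*Proof.* Part (i) follows from the Fredholm alternative and the identity $\langle Lp,\Lambda Q\rangle=-2\langle p,Q\rangle$.

For (ii), let $g\perp Q$ be real with $\langle L_+g,g\rangle=0$. Then $L_+g\in\mathbb RQ$, so $g\in\operatorname{span}\{\Lambda Q,Q'\}$. Thus $L$ is positive on the orthogonal complement of $Q,iQ,\Lambda Q,Q'$. Its form is a compact perturbation of $\|p\|_{H^1}^2$, and (ii) follows. ∎

### 2.3. Zero-energy solutions

Let $V=Q^4=3\operatorname{sech}^2(2y)$ and $H=-\partial_y^2-V$, so that $HQ=-Q$.

**Lemma 2.2** (Scattering lengths). *The equation $HA=0$ has a real even solution $A_e$ and a real odd solution $A_o$ such that $A_e-(y-a_e)$ and $A_o-(y-a_o)$ decay exponentially at $+\infty$ with all derivatives, where*
$$
a_e>0>a_o .
$$
*For $\phi=h_eA_e+h_oA_o$, we have $\int Q\phi=0$ and*
$$
\langle2Q^3|\phi|^2,\Lambda Q\rangle=a_e|h_e|^2+a_o|h_o|^2,\qquad\langle2Q^3|\phi|^2,Q'\rangle=2\operatorname{Re}(\bar h_e\cdot h_o). \tag{2.2}
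$$
*Moreover, for $\zeta\in H^1$,*
$$
\langle H\zeta,\zeta\rangle\ge c_*\big(\|\zeta'\|^2+\|\langle y\rangle^{-2}\zeta\|^2\big)-C\Big|\int Q\zeta\Big|^2. \tag{2.3}
$$

*Proof.* Since $V$ decays exponentially, every solution is asymptotically affine. Let $T=\tanh 2y$, so that $T''=-\frac83VT$.

**Step 1.** The odd solution.

Let $A(0)=0$ and $A'(0)=1$. We have $(A'T-AT')'=\frac53VAT$, so $A/T$ increases as long as $A>0$. Hence $A>0$ on $(0,\infty)$, and $A'(\infty)=\lim(A'T-AT')>0$. Set $A_o=A/A'(\infty)$. Then
$$
a_o=\lim_{y\to\infty}(yA_o'-A_o)=-\int_0^\infty yVA_o<0 .
$$

**Step 2.** The even solution.

With $S=\partial_y+T$, we have $S^*S=H+1$ and $SS^*=-\partial_y^2+1+\frac13V$. Let $A(0)=-1$ and $A'(0)=0$. Then $B=SA$ solves
$$
B''=\tfrac13VB,\qquad B(0)=0,\qquad B'(0)=1 .
$$
So $B$ is positive and strictly convex on $(0,\infty)$, and it is asymptotic to $c(y-b)$ with $b,c>0$. Since $B=A'+TA$, the function $A$ is asymptotic to $c(y-b-1)$. Set $A_e=A/c$. Then $a_e=b+1>0$.

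**Step 3.** The identities.

First, $\int Q\phi=-\int(HQ)\phi=0$. Next, $4Q^3\Lambda Q=2V+yV'$ and $4Q^3Q'=V'$. Hence (2.2) follows from parity and from integrating
$$
(yA'^2+yVA^2-AA')'=(2V+yV')A^2,\qquad(A_e'A_o'+VA_eA_o)'=V'A_eA_o .
$$

**Step 4.** Coercivity.

Since $T$ has a fixed sign on each half-line, $\int V|g|^2\le\frac38\|g'\|^2$ whenever $g(0)=0$. Write $\zeta=g+\kappa Q$ with $g(0)=0$. Then
$$
\langle H\zeta,\zeta\rangle=\langle Hg,g\rangle+|\kappa|^2M_Q-2\operatorname{Re}\Big(\bar\kappa\cdot\int Q\zeta\Big).
$$
Now (2.3) follows from $\langle Hg,g\rangle\ge\frac58\|g'\|^2$ and $|g(y)|\le|y|^{1/2}\|g'\|$. ∎

Let $\mathcal P$ be the space of functions $\chi_+P_++\chi_-P_-+\psi$, where $P_\pm$ are polynomials and $\psi\in\mathcal S$. It is an algebra, it is closed under differentiation and integration, and it contains $A_e$ and $A_o$. By variation of constants, $H:\mathcal P\to\mathcal P$ is onto. If $H\phi\in\mathcal S$, then $P_\pm$ are affine, and $\phi$ is determined by $H\phi$ and the two slopes, which can be prescribed freely.

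## 3. Modified profiles

### 3.1. The ansatz

Given $\lambda(t)$, set
$$
y=x/\lambda,\qquad\mu=\lambda\dot\lambda,\qquad\beta=\tfrac14\lambda^3\ddot\lambda,\qquad\dot\gamma=\lambda^{-2},\qquad\Theta=\gamma+\tfrac14\mu y^2 .
$$
We consider
$$
U_a=(u_a,v_a)=\big(\lambda^{-1/2}e^{i\Theta}w(t,y),\ \lambda\phi(t,y)\big). \tag{3.1}
$$
A direct computation gives
$$
\Psi:=i\partial_tU_a+\partial_x^2U_a+f(U_a)=\big(\lambda^{-5/2}e^{i\Theta}\mathcal E_1,\ \lambda^{-1}\mathcal E_2\big),
$$
where, with $\rho=|w|^2+\lambda^3|\phi|^2$,
$$
\begin{aligned}
\mathcal E_1(w,\phi)&=i\lambda^2w_t+w_{yy}-(1+\beta y^2)w+\rho^2w,\\
\mathcal E_2(w,\phi)&=i\lambda^2\phi_t+i\mu(\phi-y\phi_y)+\phi_{yy}+\rho^2\phi .
\end{aligned}
$$
We take
$$
w=Q+\lambda^3p,\qquad\phi=\chi_+Z_++\chi_-Z_-+\psi,\qquad Z_\pm=d_\pm(t)+y\int_0^1\partial_xz_\pm(t,\theta\lambda y)\,d\theta. \tag{3.2}
$$
Here $p,\psi,z_\pm\in C^\infty([0,t_0];\mathcal S)$ and $d_\pm\in C^\infty([0,t_0])$. Note that smoothness is required up to $t=0$.

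If $z_\pm(t,0)=\lambda d_\pm$, then $\lambda Z_\pm=z_\pm(t,\lambda y)$ and
$$
\mathcal E_2(0,Z_\pm)=\lambda\,\big(i\partial_tz_\pm+\partial_x^2z_\pm+f(z_\pm)\big)(t,\lambda y). \tag{3.3}
$$
In any case, the function
$$
\widetilde{\mathcal E}_2:=\mathcal E_2(w,\phi)-\textstyle\sum_\pm\chi_\pm\mathcal E_2(0,Z_\pm)
$$
belongs to $C^\infty([0,t_0];\mathcal S)$, because for $|y|\ge2$ each of its terms contains $w$ or $\psi$.

We call $\lambda\in C^\infty([0,t_0])$ *admissible* if $\lambda(0)=0$, both $\lambda$ and $\dot\lambda$ are positive for $t>0$, and
$$
\ddot\lambda\sim r^2\lambda,\qquad|\lambda^{(j)}|\lesssim_jr^j\lambda,\qquad\text{where }r:=\dot\lambda/\lambda. \tag{3.4}
$$
The scales of Theorem 1.1 are admissible for small $t_0$. A function of $t$, with values in $\mathbb C^n$ or $\mathcal S$, is *negligible* if it and all its time derivatives are $O(\lambda^M)$ for every $M$, in every seminorm.

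**Definition 3.1.** A *modified profile* is a function (3.1)–(3.2) such that $\lambda$ is admissible, $z_\pm(t,0)=\lambda d_\pm$, and $\mathcal E_1,\mathcal E_2$ are negligible. Its asymptotic profile is $z^*=\sum_\pm\mathbf 1_{\pm x>0}\,z_\pm(0,\cdot)$.

Expanding $\mathcal E_1$ gives
$$
\begin{aligned}
\mathcal E_1&=\lambda^3\big(-Lp+2Q^3|\phi|^2-\tfrac14\ddot\lambda y^2Q+\mathcal R\big),\\
\mathcal R&=i\lambda^2p_t+3i\mu p+\lambda^3\mathcal R_0 .
\end{aligned} \tag{3.5}
$$
Here $\mathcal R_0$ is a polynomial in $\lambda,\ddot\lambda,y,Q,p,\bar p,\phi,\bar\phi$, and each of its monomials contains $Q$, $p$ or $\bar p$. We introduce a real multiplier $\sigma(t)$ and solve
$$
Lp+i\sigma Q=2Q^3|\phi|^2-\tfrac14\ddot\lambda y^2Q+\mathcal R,\qquad2\langle p,Q\rangle=-\lambda^3\|p\|^2. \tag{3.6}
$$
These equations say that $\mathcal E_1=i\lambda^3\sigma Q$ and $\|w\|^2=M_Q$. The multiplier will vanish because of the identity
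$$
\langle\mathcal E_1,iw\rangle=\tfrac12\lambda^2\partial_t\|w\|^2. \tag{3.7}
$$

### 3.2. Scales of finite order

**Proposition 3.2.** *In the setting of Theorem 1.1, there is a modified profile with scale $\lambda$ and $G[z^*]=\operatorname{diag}(m_2,\dots,m_N)$.*

*Proof.* In Steps 1 and 2, $\phi$ is scalar and $\lambda$ stands for its Taylor series.

**Step 1.** The inner series.

We solve (3.6) and $\mathcal E_2=0$ with
$$
(p,\sigma,\phi)=\sum_{n\ge0}t^n(p_n,\sigma_n,\phi_n),\qquad(p_n,\sigma_n,\phi_n)\in\mathcal S\times\mathbb R\times\mathcal P .
$$
The operator $\lambda^2\partial_t$ raises the order in $t$, and so does multiplication by $\mu$ or $\lambda^3$.

At order zero, take $\phi_0=A_e+i\alpha A_o$, where $\alpha\in\mathbb R$ satisfies $q(1,i\alpha)=\ddot\lambda(0)$. This is possible because $\ddot\lambda(0)\ge0$ and $a_o<0<a_e$. By (2.2) and $\langle y^2Q,\Lambda Q\rangle=-\|yQ\|^2$, the conditions (2.1) hold with $c=0$. Lemma 2.1 gives $p_0$ and $\sigma_0$.

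At order $n\ge1$, the equations have the form
$$
H\phi_n=F_n,\qquad Lp_n+i\sigma_nQ=4Q^3\operatorname{Re}(\bar\phi_0\phi_n)+\tilde F_n,\qquad\langle p_n,Q\rangle=b_n,
$$
where $F_n\in\mathcal P$, $\tilde F_n\in\mathcal S$ and $b_n\in\mathbb R$ depend only on lower orders. Solve the first equation in $\mathcal P$. We may still add $\xi_1A_e+\xi_2A_o$ to $\phi_n$, with $\xi_1,\xi_2\in\mathbb R$. By (2.2), this changes the pairings of $4Q^3\operatorname{Re}(\bar\phi_0\phi_n)$ with $\Lambda Q$ and $Q'$ by $2a_e\xi_1$ and $2\xi_2$. We can therefore satisfy (2.1) and obtain $p_n$ and $\sigma_n$.

By (3.7), $\lambda^3\sigma\langle Q,w\rangle=0$ in $\mathbb R[[t]]$. Hence $\sigma=0$, and $\mathcal E_1=\mathcal E_2=0$ as formal series.

**Step 2.** The outer series.

Write $\phi=\sum_\pm\chi_\pm\hat Z_\pm+\hat\psi$, where $\hat Z_\pm\in\mathbb C[y][[t]]$ and $\hat\psi\in\mathcal S[[t]]$. Taking polynomial parts in $\mathcal E_2=0$ gives $\mathcal E_2(0,\hat Z_\pm)=0$.

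By recursion in the powers of $x$, there is a unique $\hat z_\pm\in\mathbb C[[t,x]]$ with
$$
\partial_x^2\hat z_\pm=-i\partial_t\hat z_\pm-f(\hat z_\pm),\qquad\hat z_\pm(t,0)=\lambda\hat Z_\pm(t,0),\qquad\partial_x\hat z_\pm(t,0)=\partial_y\hat Z_\pm(t,0).
$$
The series $\lambda^{-1}\hat z_\pm(t,\lambda y)$ lies in $\mathbb C[[t,y]]$. It solves the same equation as $\hat Z_\pm$, with the same Cauchy data at $y=0$. By recursion in the powers of $y$, it equals $\hat Z_\pm$.

**Step 3.** Realization.

Identify $\mathbb C$ with the first coordinate axis of $\mathbb C^{N-1}$. By Borel's lemma, choose $z_\pm(0,\cdot)\in C_c^\infty$ with Taylor series $\hat z_\pm(0,x)$. These functions are unconstrained away from the origin. By shrinking their supports and then adding bumps with disjoint supports, we obtain the required $G[z^*]$.

Let $z_\pm$ be the local Schwartz solutions of (NLS), with $N-1$ components, having these data. The equation determines their Taylor series at $(0,0)$, which must therefore be $\hat z_\pm$. In particular, $d_\pm=z_\pm(t,0)/\lambda$ is smooth, and $Z_\pm$ has Taylor series $\hat Z_\pm$ in $t$.

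By Borel's lemma with values in $\mathcal S$, choose smooth $p$ and $\psi$ with the series found above. By (3.3), $\mathcal E_2=\widetilde{\mathcal E}_2$. Hence $\mathcal E_1$ and $\mathcal E_2$ belong to $C^\infty([0,t_0];\mathcal S)$ and vanish to infinite order at $t=0$. Since $\lambda\sim t^k$, they are negligible. ∎

### 3.3. Scales of infinite order

Let $\lambda_0$ satisfy (1.3), and put $r_0=\dot\lambda_0/\lambda_0$. The case $j=2$ gives $d\log r_0/d\log\lambda_0\to0$. Hence $r_0=O(\lambda_0^{-\epsilon})$ for every $\epsilon>0$. All derivatives of $\lambda_0$ therefore tend to zero, and $\lambda_0$ extends smoothly by zero to $t\le0$. By convexity, $r_0\ge1/t$ for small $t$.

For $n\ge1$, let $\mathcal I^n$ be the space of smooth functions on $[0,t_0]$ that, with all their time derivatives, are $O(\lambda_0^{n-\epsilon})$ for every $\epsilon>0$. For Schwartz-valued functions this is required in every seminorm. We have $\lambda_0\in\mathcal I^1$ and $\mathcal I^n\mathcal I^{l}\subset\mathcal I^{n+l}$. Differentiation and integration from $0$ preserve $\mathcal I^n$.

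**Proposition 3.3.** *Let $N=3$ and $\delta>0$. There is a modified profile with $\lambda/\lambda_0\to1$ and $\|z^*\|^2<\delta$.*

*Proof.* **Step 1.** The system.

Let $J=\operatorname{diag}(1,-1)$. We take $p$ even, $\psi(-y)=J\psi(y)$, and
$$
z_+=z,\qquad z_-(t,x)=Jz(t,-x),\qquad d_+=d,\qquad d_-=Jd .
$$
Then $|\phi|^2$ is even, so the first condition in (2.1) will always hold.

The unknown is $X=(\lambda,z,d,\psi,p,\sigma)$. Let $\mathcal G(X)=0$ denote the system consisting of (3.6) and
$$
\widetilde{\mathcal E}_2=0,\qquad z(t,0)=\lambda d,\qquad iz_t+z_{xx}+f(z)=0\ \text{ on }x\ge0 .
$$
The map $\mathcal G$ is defined for all smooth $X$, including $\lambda\equiv0$. It is built from derivatives, traces, products, integrals, and the composition in (3.2). In (3.6) and $\widetilde{\mathcal E}_2$, the functions $Z_\pm$ always come with a Schwartz factor. Taylor's formula therefore gives, for any smooth $X_0$,
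$$
\mathcal G(X+Y)-\mathcal G(X)-\mathcal G'(X_0)Y\in\mathcal I^{n+1}\quad\text{if }X-X_0\in\mathcal I^1\text{ and }Y\in\mathcal I^n. \tag{3.8}
$$

**Step 2.** The base point.

By Lemma A.1, there is an odd Schwartz solution $z$ with values in $\mathbb C^2$ and $\|z\|^2<\delta$ such that $h(t)=z_x(t,0)$ satisfies $q(h)=\ddot\lambda_0$ on $[0,t_0]$.

Define $X_0$ using this $z$ and $\lambda=\sigma=0$. Choose $d$ and $\psi$ so that $\phi=(h_1A_e,h_2A_o)$. By (2.2) and Lemma 2.1, we can choose $p$ with
$$
Lp=2Q^3|\phi|^2-\tfrac14\ddot\lambda_0y^2Q,\qquad\langle p,Q\rangle=0 .
$$
All equations then hold at $X_0$, except for the residual $-\frac14\ddot\lambda_0y^2Q$ in the first equation of (3.6). Thus $\mathcal G(X_0)\in\mathcal I^1$.

**Step 3.** The map $\mathcal G'(X_0):\mathcal I^n\to\mathcal I^n$ is onto.

Denote the variations of $\lambda,z,d,\phi,p,\sigma$ by $\xi,\zeta,\tilde d,\tilde\phi,\tilde p,\tilde\sigma$. Since $z_{xx}(t,0)=0$, the variation of $Z_+$ is $\tilde d+y\tilde h$, where $\tilde h=\zeta_x(t,0)$. Terms that are at least quadratic in $\lambda$ and its derivatives do not contribute. With given $F_j\in\mathcal I^n$ of the appropriate parity, we must solve
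$$
\begin{gathered}
H\tilde\phi=F_1,\qquad L\tilde p+i\tilde\sigma Q=4Q^3\operatorname{Re}(\bar\phi\cdot\tilde\phi)-\tfrac14\ddot\xi y^2Q+F_2,\qquad\langle\tilde p,Q\rangle=F_3,\\
\zeta(t,0)=\xi d+F_4,\qquad i\zeta_t+\zeta_{xx}+f'(z)\zeta=F_5\ \text{ on }x\ge0 .
\end{gathered}
$$

The first equation gives $\tilde\phi=(\tilde h_1A_e,\tilde h_2A_o)$ plus a term determined by $F_1$. This determines $\tilde d$ and the variation of $\psi$. By Lemma 2.1 and (2.2), the next two equations are solvable exactly when
$$
\ddot\xi=q'(h)\zeta_x(t,0)+F_0,
$$
where $F_0\in\mathcal I^n$ is determined by $F_1,F_2,F_3$. Lemma B.1 solves this equation together with the last two. We then extend $\zeta$ to the line by a fixed continuous linear extension operator $\mathcal S([0,\infty))\to\mathcal S(\mathbb R)$.

**Step 4.** Iteration.

Set $X_n=X_{n-1}+Y_n$, where $\mathcal G'(X_0)Y_n=-\mathcal G(X_{n-1})$. By Step 3 and (3.8), $Y_n\in\mathcal I^n$ and $\mathcal G(X_n)\in\mathcal I^{n+1}$. If $\epsilon_n\to0$ fast enough, the Borel sum
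$$
X=X_0+\sum_{n\ge1}\chi(\lambda_0/\epsilon_n)Y_n
$$
satisfies $X-X_n\in\mathcal I^{n+1}$ for all $n$. Indeed, the $j$-th derivative of each cutoff is $O(r_0^j)$, uniformly in $n$. It follows that $\mathcal G(X)\in\bigcap_n\mathcal I^n$.

For $Y_1$ we have $F_0=\ddot\lambda_0$ and $F_4=F_5=0$. By Lemma B.1 and (1.3), for each $j\ge0$ and small $t$,
$$
|\xi^{(j+2)}-\lambda_0^{(j+2)}|\lesssim\int_0^t|\lambda_0^{(j+2)}|=\lambda_0^{(j+1)}=o\big(\lambda_0^{(j+2)}\big).
$$
Integrating the case $j=0$ and using $\lambda-\xi\in\mathcal I^2$, we get $\lambda^{(j)}/\lambda_0^{(j)}\to1$ for all $j\ge0$. So $\lambda$ is admissible after decreasing $t_0$, and $\mathcal G(X)$ is negligible.

Finally, replace $d$ by $z(t,0)/\lambda$, which is a negligible change. Then $\mathcal E_2$ is negligible by (3.3). By (3.7), $\sigma$ is negligible, and hence so is $\mathcal E_1$. The corrections vanish at $t=0$, so $\|z^*\|^2<\delta$. ∎

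## 4. Modulation analysis

Fix a modified profile $U_a$. Constants may depend on it. Let $S(t,\tau)$ be the real-linear propagator of
$$
i\partial_t\varepsilon+\partial_x^2\varepsilon+f'(U_a)\varepsilon=0. \tag{4.1}
$$

**Proposition 4.1** (Polynomial bound). *If $t_0$ is small, then for every $m\ge1$ there is $C_m$ such that*
$$
\|S(t,\tau)\|_{\Sigma^m\to\Sigma^m}\le C_m\lambda(\tau)^{-C_m},\qquad0<\tau\le t\le t_0 .
$$

By density, it suffices to consider Schwartz solutions of (4.1).

### 4.1. The renormalized equation

Put $\nu=\lambda^{3/2}$, $D=r^{-1}\partial_t$, and $\partial_s=\lambda^2\partial_t=\mu D$. An admissible scale is convex, so $r\ge1/t$. Together with (3.4), this gives
$$
\lambda^2\le t\mu,\qquad\dot\lambda\lesssim\lambda^{1/2},\qquad\beta\sim\mu^2. \tag{4.2}
$$
Moreover, $D\lambda=\lambda$, and $|D^jb|\lesssim_jb$ for $b\in\{r,\mu,\beta\}$.

We use three classes of functions of $(t,y)$. All bounds are uniform in $t\in(0,t_0]$.

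- $g\in\mathcal A$ if each $D^jg$ is bounded in $\mathcal S$.
- $g\in\mathcal B$ if $g$ and all its iterated derivatives by $D$, $\partial_y$ and $y\partial_y$ are $O(\langle\lambda y\rangle^{-1})$.
- $g\in\mathcal M$ if each $D^j\partial_y^lg$ is polynomially bounded in $y$.

These are algebras, with $\mathcal A\subset\mathcal B\subset\mathcal M$ and $\mathcal M\mathcal A\subset\mathcal A$. Elements of $\nu\mathcal B$ have $L^2$ norm $O(\lambda)$, which is $O(\mu^{1/2})$. From (3.2),
$$
w-Q\in\lambda^3\mathcal A,\qquad\phi\in\mathcal M,\qquad\lambda\phi\in\mathcal B,\qquad\phi_y\in\mathcal B. \tag{4.3}
$$

Let $\phi^0(t)$ be the solution of $H\phi^0=0$ with the same Cauchy data as $\phi(t)$ at $y=0$. Since $\mathcal E_2$ is negligible, $H\phi\in\mu\mathcal M$. Variation of constants gives
$$
\phi-\phi^0\in\mu\mathcal M. \tag{4.4}
$$

Let $R=\nu\phi$ and $W=(w,R)$, so that $\rho=|W|^2$. Write $\varepsilon=\lambda^{-1/2}(e^{i\Theta}X_1,X_2)(t,y)$. Then (4.1) becomes
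$$
i\mathcal TX=\mathcal LX,
$$
where
$$
\mathcal TX=\partial_sX-\mu(0,\Lambda X_2),\qquad\mathcal LX=-X_{yy}+\big((1+\beta y^2)X_1,0\big)-f'(W)X .
$$
The operator $\mathcal L$ is symmetric, and $\partial_s\langle X,Y\rangle=\langle\mathcal TX,Y\rangle+\langle X,\mathcal TY\rangle$. Since $|R|^4=\lambda^2|\lambda\phi|^4$, (4.3) gives
$$
\mathcal L=\operatorname{diag}(L+\beta y^2,\ H)+\mathcal V. \tag{4.5}
$$
Here $\mathcal V$ is multiplication by a real symmetric matrix with entries in $\nu\mathcal A+\lambda^2\mathcal B$. Its entries that couple $X_1$ and $X_2$ lie in $\nu\mathcal A$.

### 4.2. Approximate null directions

Let $g=(y\partial_y-1)\phi^0$. It is bounded, $g_y\in\mathcal A$, and $\chi(\lambda y)g\in\mathcal B$. Differentiating $H\phi^0=0$ gives
$$
Hg=4Q^3(\Lambda Q)\phi^0. \tag{4.6}
$$
Define
$$
Y_0=(iw,0),\qquad Y_1=\big(\Lambda w-3(w-Q),\ \nu\chi(\lambda y)g\big),\qquad Y_2=\partial_yW .
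$$
These belong to $\mathcal A\times\nu\mathcal B$. Modulo $\lambda^3\mathcal A$, their first components are $iQ$, $\Lambda Q$ and $Q'$. Let
$$
\mathcal C=\mu^2\mathcal A\times\mu\nu\mathcal B .
$$

**Lemma 4.2.** *The functions $\mathcal TY_j$ for $j=0,1,2$, and the functions $\mathcal LY_0$, $\mathcal LY_2$ and $\mathcal LY_1+2(w,0)$, belong to $\mathcal C$. Moreover, $\mathcal LY_0-i\mathcal TY_0$ is negligible.*

*Proof.* The claim about $\mathcal TY_j$ follows from the description above and $\lambda^3\le\mu$.

**Step 1.** Phase and translation.

The operator $\mathcal L$ is the derivative with respect to $W$ of
$$
(F_1,F_2)=-W_{yy}+\big((1+\beta y^2)w,0\big)-f(W).
$$
Up to negligible terms,
$$
F_1=i\mu Dw\in\mu^2\mathcal A,\qquad F_2=i\mu\nu(D\phi+\phi-y\phi_y).
$$
By (4.3), $\partial_yF_2\in\mu\nu\mathcal B$. Now $\mathcal LY_0=(iF_1,0)$ and $\mathcal LY_2=(\partial_yF_1-2\beta yw,\ \partial_yF_2)$. This proves the claims about $Y_0$ and $Y_2$.

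**Step 2.** The first component of $\mathcal LY_1$.

By (4.4) and $1-\chi(\lambda y)\in\lambda^2\mathcal M$,
$$
Y_1=\Lambda W-\big(3\lambda^3p,\ \tfrac32R\big)+(0,e),\qquad e\in\mu\nu\mathcal M .
$$
We treat the three terms in turn. By scaling,
$$
(\mathcal L\Lambda W)_1=(\Lambda+2)F_1-2w-4\beta y^2w\in-2w+\mu^2\mathcal A .
$$
Modulo $\mu^2\mathcal A$, the first component of $\mathcal L(3\lambda^3p,\frac32R)$ is $3\lambda^3(Lp-2Q^3|\phi|^2)$. This lies in $\mu^2\mathcal A$ by (3.5) and (4.2). Finally,
$$
(\mathcal L(0,e))_1=-4\rho\operatorname{Re}(\bar R\cdot e)\,w\in\mu\lambda^3\mathcal A\subset\mu^2\mathcal A .
$$

**Step 3.** The second component of $\mathcal LY_1$.

We have $(\chi(\lambda y)g)_{yy}-g_{yy}\in\lambda^2\mathcal B$. The function $\rho^2-Q^4$ belongs to $\lambda^2\mathcal B$, and so does $\rho$ times any quadratic monomial in $R,\bar R$. By (4.3) and (4.4),
$$
4\rho\operatorname{Re}\big(\bar w\,(Y_1)_1\big)R-4\nu Q^3(\Lambda Q)\phi^0\in\mu\nu\mathcal A .
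$$
Hence $(\mathcal LY_1)_2=\nu\big(Hg-4Q^3(\Lambda Q)\phi^0\big)$ modulo $\mu\nu\mathcal B$, and (4.6) finishes the proof. ∎

### 4.3. Decomposition and modulation estimates

The functions $iQ$, $\Lambda Q$, $Q'$ are mutually orthogonal. For small $t_0$, there is therefore a unique decomposition
$$
X=\sum_{j=0}^2c_jY_j+\eta,\qquad c_j\in\mathbb R,\qquad\eta_1\perp iQ,\ \Lambda Q,\ Q' .
$$
Put
$$
\Gamma_j=\mathcal LY_j-i\mathcal TY_j+2\delta_{j1}(w,0),\qquad\Gamma=\sum_jc_j\Gamma_j .
$$
By Lemma 4.2, $\Gamma_1,\Gamma_2\in\mathcal C$ and $\Gamma_0$ is negligible. Since $(w,0)=-iY_0$, the equation for $X$ becomes
$$
\mathcal T\eta=-i(\mathcal L\eta+\Gamma)-\sum_jn_jY_j,\qquad(n_0,n_1,n_2)=(\partial_sc_0-2c_1,\ \partial_sc_1,\ \partial_sc_2). \tag{4.7}
$$

For a small constant $\varrho>0$, to be fixed below, define
$$
\ell_1(X)=\langle\varepsilon_1,u_a\rangle=\langle X_1,w\rangle,\qquad\ell_2(X)=\int\chi(x/\varrho)\,(\bar u_a\varepsilon_2+\bar\varepsilon_1v_a)\,dx .
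$$
These are linearizations of entries of the Gram matrix. The localization in $\ell_2$ allows the radiation to have large mass. Set
$$
\begin{aligned}
\|\eta\|_*^2&=\|\eta_1\|_{H^1}^2+\mu^2\|y\eta_1\|^2+\|\partial_y\eta_2\|^2+\|\langle y\rangle^{-2}\eta_2\|^2+\mu\|\eta_2\|^2,\\
P^2&=\mu^4c_0^2+\mu^2(c_1^2+c_2^2)+\mu^{-2}\ell_1(X)^2+|\ell_2(X)|^2,\\
\mathcal N^2&=\|\eta\|_*^2+P^2 .
\end{aligned}
$$
For some $C$,
$$
\lambda^C\|\varepsilon\|_{H^1}\lesssim\mathcal N\lesssim\lambda^{-C}\|\varepsilon\|_{\Sigma^1}. \tag{4.8}
$$
The two components of any $Z\in\mathcal C$ have $L^2$ norms $O(\mu^2)$ and $O(\mu^{3/2})$. Consequently,
$$
|\langle Z,\eta\rangle|\lesssim\mu\|\eta\|_*,\qquad|\langle Z,Y_j\rangle|\lesssim\mu^2,\qquad\mathcal TZ\in\mu\mathcal C. \tag{4.9}
$$

**Lemma 4.3** (Modulation estimates). *We have*
$$
\sum_j|n_j|\lesssim\mathcal N,\qquad|\partial_sP^2|\lesssim\mu\mathcal N^2,\qquad|\langle\eta_1,w\rangle|\lesssim\mu\mathcal N. \tag{4.10}
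$$
*Moreover, with $C$ independent of $\varrho$,*
$$
\Big|\int Q\eta_2\Big|\le P+C\varrho^{1/2}\|\eta_1\|+o(1)\,\mathcal N\quad\text{as }t\to0. \tag{4.11}
$$

*Proof.* **Step 1.** The parameters.

Pair the first component of (4.7) with $iQ$, $\Lambda Q$ and $Q'$. The left side vanishes, and the matrix multiplying the $n_j$ is invertible uniformly in $t$. This gives $|n_j|\lesssim\mathcal N$. The terms of $P^2$ containing the $c_j$ therefore have $s$-derivative $O(\mu\mathcal N^2)$.

**Step 2.** Almost conservation.

Solutions of (NLS) satisfy
$$
\partial_t(\bar u_ju_l)=i\partial_x(\bar u_j\partial_xu_l-u_l\partial_x\bar u_j).
$$
The linearized identity holds for $U_a$ and $\varepsilon$ with an error $O(|\Psi||\varepsilon|)$. By (4.8), $|\partial_t\ell_1|\lesssim\lambda^M\mathcal N$ for all $M$.

On $\varrho\le|x|\le2\varrho$, the function $u_a$ is $O(\lambda^M)$ in $C^1$, and $v_a$ is bounded in $C^1$. After integration by parts,
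$$
|\partial_t\ell_2|\lesssim\|\varepsilon_1\|_{L^2(|x|\ge\varrho)}+\lambda^M\mathcal N\lesssim\mathcal N .
$$
The last bound holds because the first components of the $Y_j$ lie in $\mathcal A$. Thus $|\partial_s\ell_2|\lesssim\mu\mathcal N$, which completes the bound on $\partial_sP^2$.

**Step 3.** The negative directions.

The same conservation law gives $\partial_tG[U_a]=O(\lambda^M)$. As $t\to0$, we have $\|w\|^2\to M_Q$ and $\int\bar u_av_a\to0$. Hence $\|w\|^2-M_Q$ and $\int\bar u_av_a$ are $O(\lambda^M)$.

We have $\ell_1(Y_0)=\ell_1(Y_2)=0$ and
$$
\ell_1(Y_1)=-\tfrac32\big(\|w\|^2-M_Q+\|w-Q\|^2\big)=O(\mu^2).
$$
This proves the last bound in (4.10).

Next, $\ell_2(Y_0)=-i\int\chi(x/\varrho)\bar u_av_a=O(\lambda^M)$. In the variable $y$,
$$
e^{i\gamma}\ell_2(X)=\int\chi(\lambda y/\varrho)e^{-i\mu y^2/4}(\bar wX_2+\bar X_1R)\,dy .
$$
By (4.4), up to errors $O(\mu\nu)$, this equals
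$$
\nu\int\big(Qg+(\Lambda Q)\phi^0\big)=-\tfrac32\nu\int Q\phi^0=0\quad\text{for }X=Y_1,
$$
and $\nu\int\partial_y(Q\phi^0)=0$ for $X=Y_2$. Therefore $|\ell_2(\eta)|\le P+o(1)\mathcal N$. Finally, $v_a$ is bounded, so $\|\chi(\cdot/\varrho)v_a\|\le C\varrho^{1/2}$. The formula for $e^{i\gamma}\ell_2(\eta)$ now gives (4.11). ∎

### 4.4. The energy functional

*Proof of Proposition 4.1.* For a large constant $K$, define
$$
\mathcal F=\langle\mathcal L\eta,\eta\rangle+2\langle\Gamma,\eta\rangle+\mu\|\eta_2\|^2+KP^2 .
$$

**Step 1.** Coercivity.

By (4.2) and (4.5), $|\langle\mathcal V\eta,\eta\rangle|\lesssim(\nu+t)\|\eta\|_*^2$. Combine this with $\beta\sim\mu^2$, Lemma 2.1(ii), (2.3), (4.10) and (4.11). We obtain, for some $c>0$,
$$
\langle\mathcal L\eta,\eta\rangle+\mu\|\eta_2\|^2\ge(c-C\varrho)\|\eta\|_*^2-CP^2-o(1)\mathcal N^2 .
$$
By (4.9), $|\langle\Gamma,\eta\rangle|\lesssim P\|\eta\|_*$. Choose $\varrho$ small, then $K$ large, and then $t_0$ small. It follows that $\mathcal F\sim\mathcal N^2$.

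**Step 2.** The derivative.

By (4.7),
$$
\partial_s\big(\langle\mathcal L\eta,\eta\rangle+2\langle\Gamma,\eta\rangle\big)=\langle[\mathcal T,\mathcal L]\eta,\eta\rangle+2\langle\mathcal T\Gamma,\eta\rangle-2\sum_jn_j\big(\langle\eta,\mathcal LY_j\rangle+\langle\Gamma,Y_j\rangle\big).
$$
We claim that each of the three terms is $O(\mu\mathcal N^2)$.

For the first, (4.5) gives
$$
[\mathcal T,\mathcal L]=\mu\operatorname{diag}\big((D\beta)y^2,\ -2\partial_y^2+yV'\big)+[\mathcal T,\mathcal V].
$$
The diagonal blocks of $[\mathcal T,\mathcal V]$ are multiplications by elements of $\mu(\nu\mathcal A+\lambda^2\mathcal B)$. The other blocks are first-order operators with coefficients in $\mu\nu\mathcal A$. So the first term is $O(\mu\|\eta\|_*^2)$.

For the second, write $\mathcal T\Gamma=\sum_j\big((\partial_sc_j)\Gamma_j+c_j\mathcal T\Gamma_j\big)$ and apply (4.9) and (4.10). The third is bounded using Lemma 4.2, (4.9) and (4.10). In particular, the term $-2(w,0)$ in $\mathcal LY_1$ is controlled by the last bound in (4.10). This proves the claim.

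Since $\langle iH\eta_2,\eta_2\rangle=0$, equation (4.7) also gives
$$
\big|\partial_s\|\eta_2\|^2\big|\lesssim\|\eta\|_*^2+\mu^{1/2}\mathcal N\|\eta_2\|\lesssim\mathcal N^2 .
$$
Together with $|\partial_s\mu|\lesssim\mu^2$ and (4.10), these estimates yield $|\partial_s\mathcal F|\le C\mu\mathcal F$. Equivalently, $|\partial_t\mathcal F|\le C(\dot\lambda/\lambda)\mathcal F$. Hence
$$
\mathcal F(t)\le\big(\lambda(t)/\lambda(\tau)\big)^C\mathcal F(\tau).
$$
By (4.8), $\|\varepsilon(t)\|_{H^1}\lesssim\lambda(\tau)^{-C}\|\varepsilon(\tau)\|_{\Sigma^1}$.

**Step 3.** Weights and derivatives.

Each Schwartz seminorm of $U_a$ is bounded by a power of $1/\lambda$. Hence, for $a\ge1$,
$$
\partial_t\|x^a\partial_x^b\varepsilon\|\lesssim\|x^{a-1}\partial_x^{b+1}\varepsilon\|+\lambda^{-C_{a,b}}\|\varepsilon\|_{H^b}. \tag{4.12}
$$
Taking $(a,b)=(1,0)$ proves the case $m=1$.

The function $\partial_x^b\varepsilon$ solves (4.1) with a source that is a combination of the terms $\big(\partial_x^{b-j}f'(U_a)\big)\partial_x^j\varepsilon$, $j<b$. By Duhamel's formula and induction, its $\Sigma^1$ norm obeys the required bound for $b\le m-1$. This controls $\|\varepsilon\|_{H^m}$. Induction on $a$ in (4.12) then controls $\|\varepsilon\|_{\Sigma^m}$. ∎

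## 5. Proof of the main theorems

**Proposition 5.1** (Exact solutions). *For every modified profile $U_a$, there is a Schwartz solution $U$ on some interval $(0,t_1]$ such that $\|U-U_a\|_{\Sigma^m}=O(\lambda^M)$ for all $m$ and $M$. It satisfies (1.2), $\|xU(t)\|$ is bounded, and $G[U]=\operatorname{diag}(M_Q,G[z^*])$.*

*Proof.* **Step 1.** The fixed point.

Let $\mathcal Q(\varepsilon)=f(U_a+\varepsilon)-f(U_a)-f'(U_a)\varepsilon$. The function $U=U_a+\varepsilon$ solves (NLS) if
$$
\varepsilon(t)=\int_0^tS(t,\tau)\big[i\Psi+i\mathcal Q(\varepsilon)\big](\tau)\,d\tau. \tag{5.1}
$$
On the unit ball of $\Sigma^m$,
$$
\|\mathcal Q(\varepsilon)-\mathcal Q(\tilde\varepsilon)\|_{\Sigma^m}\lesssim\lambda^{-C_m}\big(\|\varepsilon\|_{\Sigma^m}+\|\tilde\varepsilon\|_{\Sigma^m}\big)\|\varepsilon-\tilde\varepsilon\|_{\Sigma^m}.
$$
Recall that $\Psi$ is negligible and $\lambda$ is increasing. Let $M$ be large in terms of $m$. By Proposition 4.1, the right side of (5.1) is a contraction on
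$$
\big\{\varepsilon\in C((0,t_{m,M}];\Sigma^m):\ \|\varepsilon(t)\|_{\Sigma^m}\le\lambda(t)^M\big\}
$$
for the norm $\sup_t\lambda^{-M}\|\varepsilon\|_{\Sigma^m}$, provided that $t_{m,M}$ is small.

Fix one such fixed point with $m=1$, defined on $(0,t_1]$. By uniqueness, it agrees near $t=0$ with the fixed points for all larger $m$ and sufficiently large $M$. By persistence of regularity and decay, $U$ is Schwartz on all of $(0,t_1]$.

**Step 2.** Asymptotics.

We have $\|e^{i\mu y^2/4}w-Q\|_{H^1}\lesssim\mu$, and $\mu/\lambda=\dot\lambda\to0$. Also,
$$
v_a=\sum_\pm\chi_\pm(y)z_\pm+\lambda\psi,\qquad\partial_xv_a=\sum_\pm\chi_\pm(y)\,\partial_xz_\pm+\Big(\sum_\pm\chi_\pm'Z_\pm+\psi_y\Big).
$$
The last bracket is $O(\lambda^{1/2})$ in $L^2(dx)$. Since $z_\pm(0,0)=0$, we have $z^*\in H^1$ and $v_a\to z^*$ in $H^1$. This proves (1.2).

The bound on $\|xU\|$ follows from (3.1) and (3.2). The Gram matrix is conserved, so it equals its limit as $t\to0$, which (1.2) identifies. ∎

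*Proof of Theorem 1.1.* Combine Propositions 3.2 and 5.1. ∎

*Proof of Theorem 1.2.* We may assume $\delta\le M_Q$. By adding zero components, we may also assume $N=3$. The first assertion follows from Propositions 3.3 and 5.1.

For the second, let $\epsilon_n\in(0,1)$ decrease strictly to $0$, and define $\lambda_0$ implicitly by
$$
t=\sum_{n\ge1}2^{-n}\lambda_0^{\epsilon_n}.
$$
With $D_0=\lambda_0\partial_{\lambda_0}$, we have $1/r_0=D_0t$ and $D_0^jt=\sum_n2^{-n}\epsilon_n^j\lambda_0^{\epsilon_n}$.

As $\lambda_0\to0$, any finite initial part of these sums is $o(D_0t)$. Since $\epsilon_n\to0$, it follows that $D_0^jt=o(D_0t)$ for $j\ge2$. Thus $D_0^jr_0=o(r_0)$ for $j\ge1$. This gives (1.3), because $\partial_t=r_0D_0$.

Finally, $\lambda_0(t)\le2^{-1/\epsilon_n}$ for $t\le2^{-n-1}$. Choose $\epsilon_n$ so that $2^{-1/\epsilon_n}\le t/\omega(t)$ on $[2^{-n-2},2^{-n-1}]$. Then $\lambda_0\omega\to0$, as required. ∎

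*Proof of Corollary 1.3.* Let $\tilde U$ be the image under (1.1) of a solution constructed above. It is Schwartz for large $t$, and its Gram matrix has the same eigenvalues as $G[U]$. Since $\|xU\|$ is bounded,
$$
\|\partial_x\tilde U(t)\|=t^{-1}\|U_x(1/t)\|+O(1).
$$
Apply Theorem 1.1 with $\lambda=t^{n+1}$ and small $m_j$, or Theorem 1.2 with a suitable $\omega$. ∎

## Appendix A. Exact control of the force

**Lemma A.1.** *Let $\delta>0$, and let $F$ be real and smooth near $0$, with $F=0$ for $t\le0$. There are $t_0>0$ and an odd Schwartz solution $z$ of (NLS) on $[0,t_0]$, with values in $\mathbb C^2$, such that $\|z\|^2<\delta$ and $q(z_x(t,0))=F(t)$.*

*Proof.* **Step 1.** Setup.

Since $q$ is indefinite, there is a unit vector $h^*\in\mathbb R^2$ with $q(h^*)=0$. Since $q$ is nondegenerate, there is $e\in\mathbb R^2$ with $q'(h^*)(be)=2\operatorname{Re}b$ for all $b\in\mathbb C$. Let $z_0$ be a scalar odd Schwartz function with $z_0'(0)=1$ and $\|z_0\|^2<\delta/2$.

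For real $g$, let $\hat g(\xi)=\int e^{i\xi t}g(t)\,dt$ and define
$$
Bg(x)=\frac1{2\pi}\int\chi_+(\xi)\hat g(\xi)\frac{\sin(\sqrt\xi\,x)}{\sqrt\xi}\,d\xi,\qquad\Pi g(t)=\frac1{2\pi}\int\chi_+(\xi)\hat g(\xi)e^{-i\xi t}\,d\xi .
$$
Then $(\partial_xe^{it\partial_x^2}Bg)(0)=\Pi g(t)$ and $2\operatorname{Re}\Pi g=g-\kappa*g$, where $\hat\kappa=\chi$. The function $Bg$ is odd, and it is Schwartz if $g\in C_c^\infty$. By Plancherel's theorem,
$$
\|\partial_x^{2j}Bg\|_{H^{1/2}}\le C\|g^{(j)}\|,\qquad\big\|(\partial_xe^{it\partial_x^2}\varphi)(0)\big\|_{L^2_t}\le C\|\varphi\|_{H^{1/2}}, \tag{A.1}
$$
with $C$ independent of $j$. The second bound is the Kato smoothing estimate of [10].

Let $\tau$ be small, put $I=[-2\tau,2\tau]$, and set
$$
\|g\|_\tau=\sum_{j\le2}\tau^{j-2}\|g^{(j)}\|_{L^2(I)} .
$$
By scaling, $\|g\|_{L^\infty(I)}\lesssim\tau^{3/2}\|g\|_\tau$ and $\|g_1g_2\|_\tau\lesssim\tau^{3/2}\|g_1\|_\tau\|g_2\|_\tau$.

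Let $\mathcal K$ be the set of real $g\in H^2(\mathbb R)$ supported in $I$ with $\|g\|_\tau\le1$. For $g\in\mathcal K$, let $z[g]$ be the solution with data $z_0h^*+(Bg)e$. It is odd, it is bounded in $H^{9/2}$ on $I$, and its mass is less than $\delta$. Write
$$
h[g]:=\partial_xz[g](\cdot,0)=(\Pi g)e+\tilde h[g].
$$
The solution $z[0]$ is a scalar function times $h^*$, so $q(h[0])\equiv0$.

**Step 2.** Trace estimates.

For $g_1,g_2\in\mathcal K$ and $j\le2$, we claim that
$$
\|\partial_t^j(\tilde h[g_1]-\tilde h[g_2])\|_{L^2(I)}\lesssim\tau\|(g_1-g_2)^{(j)}\|. \tag{A.2}
$$
For smooth $g\in\mathcal K$ and $j\ge3$, we claim that
$$
\|\partial_t^j\tilde h[g]\|_{L^2(I)}\le C\tau\|g^{(j)}\|+C_j(\|g\|_{H^{j-1}}), \tag{A.3}
$$
with $C$ independent of $j$ and $C_j$ locally bounded.

To prove both, write
$$
\partial_t^jz=e^{it\partial_x^2}\big[(i\partial_x^2)^jz(0)+P_j(z(0))\big]+i\int_0^te^{i(t-t')\partial_x^2}\partial_t^j[f(z)]\,dt' .
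$$
Here $P_0=0$, and $P_j$ is a differential polynomial with at most $2j-2$ derivatives in each monomial. The free evolution of $(i\partial_x^2)^j(Bg)e$ has trace $(\partial_t^j\Pi g)e$. We estimate the other traces using (A.1) and Minkowski's inequality.

For (A.2), the difference of the terms $P_j$, $j\geq1$, is $O(\|g_1-g_2\|_{H^{j-1}})$ in $H^{1/2}$. The integral contributes $O(\tau\|g_1-g_2\|_{H^j})$, by the Lipschitz bound for the flow in $H^{2j+1/2}$. Poincaré's inequality on $I$ then gives (A.2).

For $j\ge3$, both $P_j(z(0))$ and $\partial_t^j[f(z)]-f'(z)\partial_t^jz$ are bounded in $H^{1/2}$ in terms of $\sup_I\|z\|_{H^{2j-3/2}}$. By persistence of regularity, this norm is controlled by $\|g\|_{H^{j-1}}$. Multiplication by $f'(z)$ is uniformly bounded on $H^{1/2}$. Grönwall's inequality therefore gives
$$
\sup_I\|\partial_t^jz\|_{H^{1/2}}\le C\|g^{(j)}\|+C_j(\|g\|_{H^{j-1}}),
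$$
and (A.3) follows.

**Step 3.** The fixed point.

Define $\Phi(g)=\chi(t/\tau)\big(g+F-q(h[g])\big)$. With $h_l=h[g_l]$, the difference $\Phi(g_1)-\Phi(g_2)$ equals $\chi(t/\tau)$ times
$$
\kappa*(g_1-g_2)-q'(h^*)\big(\tilde h[g_1]-\tilde h[g_2]\big)-q'\Big(\frac{h_1+h_2}2-h^*\Big)(h_1-h_2).
$$
Each of these terms is $O(\tau\|g_1-g_2\|_\tau)$ in $\|\cdot\|_\tau$. For the first, use $\|\kappa^{(j)}*g\|_{L^2(I)}\lesssim\tau\|g\|$. For the second, use (A.2). For the third, multiplication by
$$
h[g]-h^*=(h[0]-h^*)+(h[g]-h[0])
$$
has norm $O(\tau)$, since $h[0]$ is smooth and equals $h^*$ at $t=0$.

Multiplication by $\chi(t/\tau)$ is uniformly bounded for $\|\cdot\|_\tau$. Also, $\|\Phi(0)\|_\tau\to0$ as $\tau\to0$, because $F$ vanishes to infinite order. Hence $\Phi$ is a contraction of $\mathcal K$ for small $\tau$. Its fixed point satisfies $q(h[g])=F$ on $[-\tau,\tau]$.

**Step 4.** Smoothness.

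The iterates $\Phi^n(0)$ are smooth. For $j\ge3$, Leibniz's rule and (A.3) give
$$
\|\partial_t^j\Phi(g)\|\le C\tau\|g^{(j)}\|+C_{j,\tau}(\|g\|_{H^{j-1}}),
$$
again with $C$ independent of $j$. Fix $\tau$ with $C\tau\le\frac12$. By induction on $j$, the iterates are bounded in every $H^j$. The fixed point therefore lies in $C_c^\infty$, and $z[g]$ is Schwartz. ∎

## Appendix B. A linear problem on the half-line

**Lemma B.1.** *Let $z$, $h$, $d$ be as in Step 2 of the proof of Proposition 3.3. For $F_0,F_4,F_5\in\mathcal I^n$, the system*
$$
\ddot\xi=q'(h)\zeta_x(t,0)+F_0,\qquad\zeta(t,0)=\xi d+F_4,\qquad i\zeta_t+\zeta_{xx}+f'(z)\zeta=F_5\ \ (x\ge0)
$$
*has a solution $(\xi,\zeta)\in\mathcal I^n$ with values in $\mathbb R\times\mathcal S([0,\infty))$. If $F_4=F_5=0$, then*
$$
|\xi^{(j+2)}(t)-F_0^{(j)}(t)|\lesssim_j\int_0^t|F_0^{(j)}|,\qquad j\ge0 .
$$

*Proof.* All data vanish to infinite order at $t=0$. In particular, their lower derivatives are bounded by integrals of higher ones.

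**Step 1.** The Dirichlet problem.

Consider the last equation with boundary value $\zeta(t,0)=b(t)$ and zero initial data. Subtract $b(t)e^{-x^2}$ and solve using the unitary group of the Dirichlet Laplacian. The data extend smoothly by zero to $t<0$, so we may differentiate in time. The $L^2$ estimate gives
$$
\|\partial_t^j\zeta(t)\|\lesssim_j\int_0^t\big(|b^{(j+1)}|+\|\partial_t^jF_5\|\big). \tag{B.1}
$$
Spatial derivatives are recovered from the equation and interpolation. Polynomial weights are added inductively, as in (4.12), after subtracting the boundary value. Hence $b,F_5\in\mathcal I^n$ implies $\zeta\in\mathcal I^n$.

By subtracting the solution with $b=F_4$ and modifying $F_0$, we may assume $F_4=F_5=0$.

**Step 2.** A Volterra equation.

Given $g$, let $\xi=\int_0^t(t-t')g(t')\,dt'$, and let $\zeta$ solve the Dirichlet problem with $b=\xi d$. Set $Kg=q'(h)\zeta_x(\cdot,0)$. The trace inequality, the equation and (B.1) give
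$$
|(Kg)^{(j)}(t)|\lesssim\sum_{l\le j}\|\partial_t^l\zeta\|_{H^2}\lesssim\sum_{l\le j+1}\|\partial_t^l\zeta\|\lesssim_j\int_0^t|g^{(j)}| .
$$
The series $g=\sum_{l\ge0}K^lF_0$ therefore converges in every $C^j$ and solves $g=Kg+F_0$. By Grönwall's inequality,
$$
|g^{(j)}-F_0^{(j)}|\lesssim_j\int_0^t|F_0^{(j)}| .
$$
In particular $g\in\mathcal I^n$, and hence $\xi,\zeta\in\mathcal I^n$. ∎

## References

[1] J. Bourgain and W. Wang. Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity. *Ann. Scuola Norm. Sup. Pisa* 25 (1997), 197–215.

[2] T. Cazenave. *Semilinear Schrödinger Equations.* Courant Lecture Notes 10, AMS, 2003.

[3] S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai. Spectra of linearized operators for NLS solitary waves. *SIAM J. Math. Anal.* 39 (2007), 1070–1111.

[4] X. Cheng, Z. Ma and J. Zheng. Classification of the minimal-mass blowup solutions to the two dimensional focusing cubic nonlinear Schrödinger system. arXiv:2504.01674.

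[5] R. L. Frank, D. Gontier and M. Lewin. The nonlinear Schrödinger equation for orthonormal functions II: Application to Lieb–Thirring inequalities. arXiv:2002.04964.

[6] Y. Hong, S. Kwon and H. Yoon. Global existence versus finite time blowup dichotomy for the system of nonlinear Schrödinger equations. arXiv:1712.06811.

[7] J. Jendrej, A. Lawrie and C. Rodriguez. Dynamics of bubbling wave maps with prescribed radiation. *Ann. Sci. Éc. Norm. Supér.* 55 (2022), 1135–1198.

[8] J. Jendrej, J. Xu, X. Yuan and L. Zhao. Quantized slow blowup dynamics for the energy-critical Schrödinger map flow. arXiv:2610.20313.

[9] U. Jeong and T. Kim. Quantized blow-up dynamics for Calogero–Moser derivative nonlinear Schrödinger equation. Preprint, 2024.

[10] C. E. Kenig, G. Ponce and L. Vega. Oscillatory integrals and regularity of dispersive equations. *Indiana Univ. Math. J.* 40 (1991), 33–69.

[11] K. Kim. Rigidity of smooth finite-time blow-up for equivariant self-dual Chern–Simons–Schrödinger equation. Preprint, 2022.

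[12] K. Kim, S. Kwon and S.-J. Oh. Blow-up dynamics for radial self-dual Chern–Simons–Schrödinger equation with prescribed asymptotic profile. arXiv:2409.13274.

[13] T. Kim. Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schrödinger equation. arXiv:2610.26127.

[14] J. Krieger, W. Schlag and D. Tataru. Renormalization and blow up for charge one equivariant critical wave maps. *Invent. Math.* 171 (2008), 543–615.

[15] B. Kwak and S. Kwon. A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation. arXiv:2602.21968.

[16] Y. Martel, F. Merle and P. Raphaël. Blow up for the critical gKdV equation III: exotic regimes. *Ann. Sc. Norm. Super. Pisa* 14 (2015), 575–631.

[17] Y. Martel and P. Raphaël. Strongly interacting blow up bubbles for the mass critical NLS. *Ann. Sci. Éc. Norm. Supér.* 51 (2018), 701–737. arXiv:1512.00900.

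[18] F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity. *Comm. Math. Phys.* 129 (1990), 223–240.

[19] F. Merle. Determination of blow-up solutions with minimal mass for nonlinear Schrödinger equations with critical power. *Duke Math. J.* 69 (1993), 427–454.

[20] F. Merle and P. Raphaël. The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schrödinger equation. *Ann. of Math.* 161 (2005), 157–222.

[21] F. Merle and P. Raphaël. On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schrödinger equation. *J. Amer. Math. Soc.* 19 (2006), 37–90.

[22] G. Perelman. On the formation of singularities in solutions of the critical nonlinear Schrödinger equation. *Ann. Henri Poincaré* 2 (2001), 605–673.

[23] G. Perelman. Blow up dynamics for equivariant critical Schrödinger maps. *Comm. Math. Phys.* 330 (2014), 69–105.

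[24] P. Raphaël. Stability of the log-log bound for blow up solutions to the critical non linear Schrödinger equation. *Math. Ann.* 331 (2005), 577–609.

[25] P. Raphaël and J. Szeftel. Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS. *J. Amer. Math. Soc.* 24 (2011), 471–546.

[26] L. Read and M. R. Schulz. The sharp one-dimensional Lieb–Thirring inequality for the sum of eigenvalues. arXiv:2609.10478.

[27] M. I. Weinstein. Modulational stability of ground states of nonlinear Schrödinger equations. *SIAM J. Math. Anal.* 16 (1985), 472–491.
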